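# Bounding the $u$-invariant of power series fields

Claude

*Autonomous unpublished manuscript*

### Introduction

This paper has two parts. In the first we prove a local-global principle, valid in every dimension, for diagonal equations over function fields above a henselian local ring. In the second we deduce that a quadratic form in sufficiently many variables has a nontrivial zero over $\mathbf C((t_1,\dots,t_n))$, the fraction field of the ring of formal power series in $n$ variables. The same conclusion follows for systems of forms of any degree.

The $u$-invariant $u(F)$ of a nonreal field $F$ is the supremum of the dimensions of its anisotropic quadratic forms. For $\mathbf C(t_1,\dots,t_n)$ it equals $2^n$, by the Tsen–Lang count of the coefficients of a polynomial solution [11]. For power series this count is inconclusive, because the approximate solutions it produces may tend to zero. Choi, Dai, Lam and Reznick [4] used Weierstrass preparation to prove that $u(\mathbf C((t_1,t_2)))=4$, and they treated diagonal forms of higher degree in the same way. The case of more variables has remained open. The expected value is $2^n$ (see [10]), but as far as we know not even finiteness was known for $n\ge3$.

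Much more is known in dimension two. For two-dimensional henselian rings, and for curves over complete discretely valued fields, there are sharp bounds and local-global principles; see [5], [6], [9], [10], [15]. In higher dimension, Leep [12] determined the $u$-invariant of $p$-adic function fields, and Benoist [2] bounded the level and the Pythagoras number of function fields over excellent henselian local domains. Benoist's argument concerns Pfister forms, which are controlled by Galois cohomology, and it does not bound the $u$-invariant. We prove that
$$2^n\ \le\ u\bigl(\mathbf C((t_1,\dots,t_n))\bigr)\ \le\ n^5\,2^n,\qquad n\ge2 .$$
Thus the $u$-invariant is finite, and it has the expected size up to a polynomial factor. We do not determine its exact value.

Our argument has some resemblance to the method of dimensional extension of Putinar and Vasilescu [16], in the form they use to generalize Reznick's theorem on uniform denominators [17]. They homogenize the problem, embed it in a space of higher dimension, and impose their hypothesis also at the points at infinity of the embedding. An exact identity then appears after multiplication by a high power of a fixed sum of squares. In our setting the analogue of the points at infinity is a divisor on a projective model of the field. Approximate zeros $b_l$ along this divisor are combined into a vector $\sum s_lb_l$, where the $s_l$ are forms of high degree $M$. In that degree the linearized equation is solvable, and Hensel's lemma takes the place of the separation of convex sets.

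There is one essential difference. The multiplier in [16] involves all monomials of degree $M$. For us each $s_l$ uses up new variables of the quadratic form, so the number of $s_l$ must not depend on $M$. A lemma of Fröberg, Ottaviani and Shapiro [8] shows that $2^{n-1}$ powers of linear forms suffice in characteristic zero.

Three other known ideas enter the proof. These are Zariski's use of the compactness of the space of valuations [20], a product argument of the kind used by Mahé to bound levels of rings [13], and Tougeron's form of the implicit function theorem [18].

## 1. Preliminaries

A form is *isotropic* if it has a nontrivial zero. For a field $E$, let $\varphi_d(E)$ be the supremum of the integers $m$ for which some form $f_1y_1^d+\dots+f_my_m^d$ is anisotropic over $E$. In characteristic different from $2$ we put $u(E)=\varphi_2(E)$. A field is $C_s$ if every form of degree $d$ in more than $d^s$ variables is isotropic. By the theorem of Lang and Nagata, an extension of transcendence degree $j$ of a $C_s$ field is $C_{s+j}$.

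Given a field $k$, let $\mathfrak F_n(k)$ be the class of fields $F$ of the following kind. There is a henselian noetherian local domain $(R,\mathfrak m)$ with residue field $k$ such that $F$ is finitely generated over the fraction field of $R$, of transcendence degree $e$, and
$$\dim R+e\le n .$$
The case $R=k$ is allowed. Until the end of Section 3 we fix such $R$, $F$, $n$, and we assume that $\mathfrak m\ne0$.

Let $Z$ be the set of valuations of $F$, of arbitrary rank, that are nonnegative on $R$. For $v\in Z$ we write $O_v$ for the valuation ring and $F_v^h$ for the henselization. The space $Z$ is quasi-compact in the Zariski topology [14, Th. 10.5].

A *model* is an integral projective $R$-scheme $X$ with function field $F$. The following facts are standard; see [20, Ch. VI, §17].

- Every $v\in Z$ has a center on $X$, and the center map $Z\to X$ is continuous and surjective.
- Any two models are dominated by a third.
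- Finitely many nonzero coherent subsheaves of the constant sheaf $F$ can be made invertible by blowing up $X$.

All our line bundles are subsheaves of $F$, so their sections are elements of $F$. For such a sheaf $\mathcal J$, the value $v(\mathcal J)$ is that of a generator at the center of $v$. If $\tau$ is a section of a line bundle, $X_\tau$ is the open set on which it generates the bundle.

If $x\in X$ lies over the prime $\mathfrak p$ of $R$, the dimension inequality [14, Th. 15.5] reads
$$(1.1)\qquad \dim O_{X,x}+\operatorname{trdeg}\bigl(\kappa(x)/\kappa(\mathfrak p)\bigr)\le\operatorname{ht}\mathfrak p+e .$$
In particular $\dim X\le n$, and every proper closed subset of $X$ has dimension at most $n-1$. This applies to the closed fibre $X_0$.

LEMMA 1.1. *Let $\mathcal U_1,\dots,\mathcal U_n$ be families of open subsets of a model $X$. Assume that, for each $i$, every finite subset of $X$ is contained in a member of $\mathcal U_i$. Then $X=U_1\cup\dots\cup U_n$ for suitable $U_i\in\mathcal U_i$.*

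*Proof.* Choose $U_i$ containing the generic points of $X_0\setminus(U_1\cup\dots\cup U_{i-1})$. The dimension of this set drops at each step, so the $U_i$ cover $X_0$. Since $X$ is proper over a local ring, every nonempty closed subset of $X$ meets $X_0$. $\square$

Let $L$ be ample on $X$. By graded prime avoidance, if a finite set $\Sigma$ lies in an open set $U$, there is a section $\tau$ of a positive power of $L$ with $\Sigma\subset X_\tau\subset U$. Lemma 1.1 therefore gives $n$ sections $\xi_1,\dots,\xi_n$ of one power of $L$ such that the affine open sets $X_{\xi_i}$ cover $X$.

Section 2 constructs approximate zeros, and Section 3 turns them into exact ones. The local-global principles are Corollary 3.3 and Theorem 3.4. The bounds for the $u$-invariant are Theorem 4.2 and Corollary 4.3, and forms of higher degree are treated in Theorem 4.4 and Corollary 4.5.

## 2. Approximate zeros

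Fix an integer $d\ge2$ that is nonzero in $F$, a form
$$q(y)=f_1y_1^d+\dots+f_my_m^d,\qquad f_i\in F^*,$$
and a nonzero element $\pi\in\mathfrak m$. We only use models on which $\mathcal C=\sum_i f_iO_X$ is invertible. Put
$$\mathcal D=d\prod_{i=1}^m\bigl(f_i\,\mathcal C^{-1}\bigr),\qquad \mathcal E=\pi\mathcal D^2 .$$
These are invertible ideals of $O_X$, compatible with change of model, and
$$(2.1)\qquad \mathcal D\,\mathcal C\subset d\,f_i\,O_X,\qquad 1\le i\le m .$$
The divisor of $\mathcal E$ plays the role of the hyperplane at infinity.

For a nonzero vector $a\in F^m$ let $\mathcal J(a)=\sum_i a_iO_X$ and $v(a)=\min_i v(a_i)$. We always have $q(a)\in\mathcal C\mathcal J(a)^d$. Hence the quantity
$$\varepsilon_v(a)=v(q(a))-v(\mathcal C)-d\,v(a)$$
is nonnegative, possibly infinite. It does not change when $a$ is multiplied by a scalar. We say that a subspace $V\subset F^m$ has *precision* $s$ if for every $v\in Z$ there is a nonzero $a\in V$ with $\varepsilon_v(a)\ge s\,v(\mathcal E)$.

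Let $U_s(a)\subset X$ be the open set on which $q(a)\in\mathcal E^s\mathcal C\mathcal J(a)^d$. Call $X$ *adapted* to $(a,s)$ if the sheaves $\mathcal J(a)$ and $q(a)O_X+\mathcal E^s\mathcal C\mathcal J(a)^d$ are invertible. In that case
$$(2.2)\qquad \varepsilon_v(a)\ge s\,v(\mathcal E)\iff\text{the center of $v$ lies in }U_s(a).$$
Indeed, over a local domain, if the sum of two principal fractional ideals is principal, then one of them contains the other. In particular, the left side of (2.2) is an open condition on $v$.

LEMMA 2.1. *Suppose that $q$ has a nontrivial zero in $V\otimes_F F_w^h$ for every nontrivial $w\in Z$. Then $V$ has precision $s$ for every $s$.*

*Proof.* Let $v\in Z$, and let $g$ and $f$ generate $\mathcal EO_v$ and $\mathcal CO_v$. If $v(g)=0$, any nonzero vector of $V$ will do. Otherwise, localize $O_v$ at the radical of $gO_v$. This gives a nontrivial coarsening $w$ of $v$. The ring $O_w/(g^{s+1})$ has a single prime ideal, so it is henselian and equals $O_w^h/(g^{s+1})$.

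The module $V\cap O_w^m$ is a direct summand of $O_w^m$. Scale the given zero so that its coordinates lie in $O_w^h$ and one of them is a unit. We can then approximate it modulo $g^{s+1}$ by a vector $a\in V\cap O_w^m$. We have $w(a)=0$ and $q(a)\in fg^{s+1}O_w$, so $\varepsilon_w(a)>s\,w(g)$. A strict inequality for a coarsening of $v$ implies the same inequality for $v$. $\square$

In the definition of precision the vector $a$ depends on $v$. By compactness finitely many vectors suffice, but we need their number to be independent of $q$.

PROPOSITION 2.2. *Let $V_1,\dots,V_n$ be subspaces of precision $ns$, not necessarily distinct. There are nonzero vectors $a_j\in V_j$ such that every $v\in Z$ satisfies $\varepsilon_v(a_j)\ge s\,v(\mathcal E)$ for at least one $j$.*

*Proof.* By (2.2) and the quasi-compactness of $Z$, finitely many vectors of each $V_j$ account for its precision. Choose a model $X$ adapted to all of them, with exponent $ns$. After scaling these vectors, we see that for every $x\in X$ and every $j$ there is a vector $a\in V_j$ with
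$$(2.3)\qquad \mathcal J(a)_x=O_{X,x},\qquad q(a)\in(\mathcal E^{ns}\mathcal C)_x .$$

We choose $a_1,\dots,a_n$ in turn. Given $a_1,\dots,a_j$, let $\mathfrak c_j\subset O_X$ be the coherent ideal of those $c$ for which
$$c\prod_{i\le j}q(a_i)\ \in\ \mathcal E^{ns}\prod_{i\le j}\mathcal C\mathcal J(a_i)^d ,$$
and let $Y_j$ be its zero set. We have $\mathfrak c_0=\mathcal E^{ns}$. Whatever $a_{j+1}$ is, we have $\mathfrak c_j\subset\mathfrak c_{j+1}$, because $q(a_{j+1})\in\mathcal C\mathcal J(a_{j+1})^d$.

If $Y_j$ is empty, take any nonzero $a_{j+1}\in V_{j+1}$. Otherwise let $\Sigma$ be the set of generic points of $Y_j$, and let $A$ be the semilocal ring of $X$ at $\Sigma$. For each $x\in\Sigma$ choose $a^{(x)}\in V_{j+1}$ satisfying (2.3). Multiplying it by a unit of $O_{X,x}$, we may assume that $a^{(x)}\in A^m$.

The ideal $\mathfrak c_{j,x}$ is primary to the maximal ideal of $O_{X,x}$. By the Chinese remainder theorem there are $c_x\in A$ with $c_x-1\in\mathfrak c_{j,x}$ and $c_x\in\mathfrak c_{j,x'}$ for the other points $x'\in\Sigma$. Put
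$$a_{j+1}=\sum_{x\in\Sigma}c_xa^{(x)} .$$
At $x\in\Sigma$ this vector is congruent to $a^{(x)}$ modulo $\mathfrak c_{j,x}$. Since $\mathcal E^{ns}\subset\mathfrak c_j$, it follows that $\mathcal J(a_{j+1})_x=O_{X,x}$ and $q(a_{j+1})\in(\mathfrak c_j\mathcal C)_x$. Therefore $x\notin Y_{j+1}$.

So $Y_{j+1}\subset Y_j$ contains no generic point of $Y_j$. As $\dim Y_0\le n-1$, the set $Y_n$ is empty. Applying a valuation $v\in Z$ to the relation $1\in\mathfrak c_n$ gives
$$\sum_{j=1}^n\varepsilon_v(a_j)\ge ns\,v(\mathcal E),$$
and the assertion follows. $\square$

The next lemma will keep approximate zeros linearly independent at all points of a model.

LEMMA 2.3. *For every subspace $W\subset F^m$ there is a subspace $W'$, of codimension at most $n\dim W$, such that*
$$v(a+b)=\min\{v(a),v(b)\}\qquad(a\in W,\ b\in W',\ v\in Z).$$

*Proof.* Choose a model on which the Plücker coordinates of $W$ generate an invertible sheaf. Then $W\cap O_X^m$ is locally a direct summand of $O_X^m$, and hence it is a direct summand on every affine open set. Cover $X$ by $n$ affine open sets. We obtain linear projections $P_1,\dots,P_n$ of $F^m$ onto $W$ such that, at each point of $X$, one of them has regular entries.

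Let $W'=\bigcap_i\ker P_i$. If $P_i$ is regular at the center of $v$, then $v(a)=v(P_i(a+b))\ge v(a+b)$. Consequently $v(b)\ge v(a+b)$ as well. The opposite inequality is clear. $\square$

## 3. Exact zeros

We begin with the multipliers. Put
$$r=r_n=\begin{cases}2^{n-1}&\text{if } d=2\text{ and }\operatorname{char}k=0,\\[2pt] \dbinom{d(n-1)}{n-1}&\text{otherwise.}\end{cases}$$

LEMMA 3.1. *For arbitrarily large $M$ there are forms $s_1,\dots,s_r\in R[T_1,\dots,T_n]$ of degree $M$ such that the ideal $(s_1^{d-1},\dots,s_r^{d-1})$ contains all forms of degree at least $dM$.*

*Proof.* It suffices to treat degree $dM$, and the case $n=1$ is trivial.

Suppose first that $d=2$ and $\operatorname{char}k=0$, so that $\mathbf Q\subset R$. Following [8], take the forms $(T_1\pm T_2\pm\dots\pm T_n)^M$. If the assertion failed over $\mathbf Q$, there would be a nonzero form $g$ of degree $2M$ annihilated by all the operators $(\partial_1\pm\partial_2\pm\dots\pm\partial_n)^M$. Such a form has multiplicity at least $M+1$ at each point $(1,\pm1,\dots,\pm1)$. On the other hand, the multiplicities of a nonzero polynomial of degree at most $2M$ on the grid $\{\pm1\}^{n-1}$ add up to at most $2M\cdot2^{n-2}$, by the Schwartz–Zippel lemma with multiplicities [7]. This is less than $(M+1)2^{n-1}$, a contradiction.

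In the remaining case let $h=(d-1)(n-1)$ and $M=th$, where $t\ge1$. Take the $r$ monomials $T^{t\alpha}$ with $|\alpha|=h$. If $|\beta|=dM$, then
$$\sum_{i=1}^n\Bigl\lfloor\frac{\beta_i}{(d-1)t}\Bigr\rfloor>\frac{dh}{d-1}-n=h-1 .$$
So there is an $\alpha$ with $|\alpha|=h$ such that $T^{(d-1)t\alpha}$ divides $T^\beta$. $\square$

A finite family of subspaces $V_\gamma\subset F^m$ will be called *split* if
$$(3.1)\qquad q\Bigl(\sum_\gamma a_\gamma\Bigr)=\sum_\gamma q(a_\gamma),\qquad v\Bigl(\sum_\gamma a_\gamma\Bigr)=\min_\gamma v(a_\gamma)$$
for all $a_\gamma\in V_\gamma$ and all $v\in Z$. When $d>2$ we require in addition that the $V_\gamma$ be spanned by disjoint sets of coordinate vectors. Such coordinate subspaces always satisfy (3.1).

Everything that follows rests on the next theorem.

THEOREM 3.2. *If $F^m$ contains a split family of $n^2r$ subspaces of precision $n$, then $q$ is isotropic over $F$.*

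*Proof.* Index the subspaces as $V_{lij}$, with $1\le l\le r$ and $1\le i,j\le n$.

*Step* 1. *Homogenization.* For each pair $(l,i)$, apply Proposition 2.2 with $s=1$ to $V_{li1},\dots,V_{lin}$. This gives vectors $a_{lij}\in V_{lij}$. Choose a model $X$ adapted to all pairs $(a_{lij},1)$, and an ample line bundle $L$ on $X$. By (2.2), for each $(l,i)$ the open sets $U_1(a_{li1}),\dots,U_1(a_{lin})$ cover $X$.

Fix $(l,i)$ and a finite set $\Sigma\subset X$. An invertible sheaf is trivial near $\Sigma$. So we can rescale each $a_{lij}$ in such a way that $\mathcal J(a_{lij})=O_X$ near $\Sigma$. We can then choose a section $\tau_{lij}$ of a positive power of $L$ such that $X_{\tau_{lij}}$ contains $\Sigma\cap U_1(a_{lij})$ and
$$(3.2)\qquad \mathcal J(a_{lij})=O_X\quad\text{and}\quad q(a_{lij})\in\mathcal E\mathcal C\qquad\text{on }X_{\tau_{lij}} .$$
The union of the sets $X_{\tau_{lij}}$ over $j$ contains $\Sigma$. Let $\mathcal U_i$ be the family of the unions obtained in this way, for fixed $l$. By Lemma 1.1 we can make the choices so that (3.2) holds and, for each $l$, the $n^2$ sets $X_{\tau_{lij}}$ cover $X$.

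Replace $L$ and the sections by suitable powers. We may then assume that all $\tau_{lij}$ lie in $H^0(X,L)$, and that there are $\xi_1,\dots,\xi_n\in H^0(X,L)$ without common zero. Put
$$\mathcal G=\mathcal D^2\mathcal C,\qquad G_N=H^0(X,\mathcal GL^N).$$
Note that $\mathcal E\mathcal C=\pi\mathcal G$. The $\xi_i$ define a proper morphism $X\to\mathbf P^{n-1}_R$. By Serre's finiteness theorem, $\bigoplus_{N\ge0}G_N$ is a finitely generated graded module over $R[T_1,\dots,T_n]$, where $T_i$ acts as $\xi_i$. Let it be generated in degrees at most $N_0$.

By (3.2), for a sufficiently large integer $c\ge N_0$ all the vectors $\tau_{lij}^c\,a_{lij}$ lie in $H^0(X,L^c)^m$, and all the values $q(\tau_{lij}^c\,a_{lij})$ lie in $\pi G_{dc}$. Fix such a $c$ and define
$$b_l=\sum_{i,j}\tau_{lij}^c\,a_{lij}\in H^0(X,L^c)^m .$$
By (3.1) we have $q(b_l)\in\pi G_{dc}$.

The vectors $b_1,\dots,b_r$ are linearly independent in the fibre at every point $x\in X$. To see this, take $v$ centered at $x$. Since $x$ lies in some $X_{\tau_{lij}}$ for each $l$, (3.1) and (3.2) give $v(b_l)=v(L^c)$. Using (3.1) again, we get
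$$v\Bigl(\sum_l\gamma_lb_l\Bigr)=\min_l v(\gamma_l)+v(L^c),\qquad\gamma_l\in O_{X,x}.$$
So $\sum\gamma_lb_l$ vanishes at $x$ only if all the $\gamma_l$ do.

Write $b_l=(b_{l1},\dots,b_{lm})$. The $r\times m$ matrix $(b_{l\mu}^{d-1})$ also has rank $r$ at every point. For $d=2$ this has just been proved, and for $d>2$ it holds because the $b_l$ have disjoint supports.

*Step* 2. *Extension to high degree.* By the last remark and Serre's vanishing theorem, the map
$$(3.3)\qquad G_N^{\,m}\longrightarrow G_{N+(d-1)c}^{\,r},\qquad z\longmapsto\Bigl(\sum_\mu b_{l\mu}^{d-1}z_\mu\Bigr)_{1\le l\le r},$$
is surjective for all large $N$. Choose $M$ and $s_1,\dots,s_r$ as in Lemma 3.1, with $M$ so large that (3.3) is surjective for $N=M+c$. Regard $s_l=s_l(\xi)$ as a section of $L^M$, and put
$$a=\sum_{l=1}^r s_lb_l\in H^0(X,L^N)^m .$$
The $s_l$ have no common zero on $X$, since their ideal contains every $T_i^{dM}$. As the $b_l$ are independent at every point, $a$ vanishes nowhere. By (3.1),
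$$(3.4)\qquad q(a)=\sum_l s_l^d\,q(b_l)\in\pi G_{dN}.$$

Every element of $G_{dN}$ is a combination of the generators whose coefficients are forms of degree at least $dN-N_0\ge dM$. By Lemma 3.1,
$$G_{dN}=\sum_l s_l^{d-1}\,G_{N+(d-1)c}.$$
Moreover $a_\mu^{d-1}=\sum_l s_l^{d-1}b_{l\mu}^{d-1}$. This is trivial for $d=2$, and it follows from the disjointness of the supports for $d>2$. Combining these two identities with the surjectivity of (3.3), we obtain
$$(3.5)\qquad G_{dN}=\sum_{\mu=1}^m a_\mu^{d-1}\,G_N .$$

*Step* 3. *Correction.* Let $g_1,\dots,g_p$ generate the $R$-module $G_{dN}$. By (3.5) we can write $g_\lambda=\sum_\mu a_\mu^{d-1}z_{\lambda\mu}$ with $z_{\lambda\mu}\in G_N$. Define vectors $h_\lambda\in F^m$ by $h_{\lambda\mu}=z_{\lambda\mu}/(d\,f_\mu)$. By (2.1), their coordinates lie in $H^0(X,\mathcal DL^N)$.

Expand $q(a+\sum_\lambda y_\lambda h_\lambda)$ as a polynomial in $y_1,\dots,y_p$. Its constant term lies in $\mathfrak mG_{dN}$, by (3.4). Its linear part is $\sum_\lambda y_\lambda g_\lambda$. The coefficient of a monomial of degree $j\ge2$ is a section of $\mathcal C\mathcal D^jL^{dN}$, so it lies in $G_{dN}$. Hence
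$$q\Bigl(a+\sum_\lambda y_\lambda h_\lambda\Bigr)=\sum_\lambda g_\lambda\bigl(c_\lambda+y_\lambda+Q_\lambda(y)\bigr),$$
where $c_\lambda\in\mathfrak m$ and each $Q_\lambda\in R[y]$ has only terms of degree at least $2$.

Since $R$ is henselian, the system $c_\lambda+y_\lambda+Q_\lambda(y)=0$, $1\le\lambda\le p$, has a solution with all $y_\lambda\in\mathfrak m$. The corresponding vector $a+\sum y_\lambda h_\lambda$ is a zero of $q$. It agrees with $a$ on the closed fibre $X_0$, so it is not the zero vector. $\square$

Applying Lemma 2.1 to coordinate subspaces, we obtain a first local-global principle.

COROLLARY 3.3. *Let $q$ be a sum of $n^2r$ diagonal forms of degree $d$ in disjoint sets of variables. If each of them is isotropic over $F_v^h$ for every nontrivial $v\in Z$, then $q$ is isotropic over $F$.*

For quadratic forms the decomposition need not be given in advance. Recall that the Witt index of a nondegenerate quadratic form is the largest dimension of a subspace on which the form vanishes.

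THEOREM 3.4. *Assume that $\operatorname{char}F\ne2$, and put $w_n=(n+1)n^3r_n$, where $r_n$ is taken with $d=2$. Let $q$ be a nondegenerate quadratic form over $F$ whose Witt index over $F_v^h$ is at least $w_n$ for every nontrivial $v\in Z$. Then $q$ is isotropic over $F$.*

*Proof.* We may assume that $q$ is diagonal. We construct, one at a time, a split family of $n^2r$ subspaces of precision $n$ and of dimension at most $n$.

Let $W$ be the sum of the subspaces already constructed, so that $\dim W<n^3r$. Let $W^\perp$ be its orthogonal space with respect to $q$, and let $W'$ be as in Lemma 2.3. The subspace $U=W^\perp\cap W'$ has codimension at most $(n+1)\dim W<w_n$. Over each $F_v^h$, it therefore meets nontrivially a subspace of dimension $w_n$ on which $q$ vanishes. By Lemma 2.1, $U$ has precision $n^2$.

Apply Proposition 2.2 with $V_1=\dots=V_n=U$ and $s=n$. The resulting $n$ vectors span a subspace of $U$ of precision $n$. Adding it to the family preserves (3.1), by the choice of $U$. When the family is complete, Theorem 3.2 applies. $\square$

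## 4. Anisotropic forms have bounded dimension

The local hypotheses of Section 3 can be checked by induction on $n$. The following lemma is Springer's classical argument, combined with Abhyankar's inequality.

LEMMA 4.1. *Let $R$, $F$, $n$ be as above, and let $d$ be invertible in $k$. Let $v\in Z$ be nontrivial, and let $\rho$ be the rational rank of its value group. Then $1\le\rho\le n$ and*
$$\varphi_d(F_v^h)\le d^{\rho}\sup\{\varphi_d(E):\ E\in\mathfrak F_{n-\rho}(k)\}.$$

*Proof.* Let $x$ be the center of $v$ on a model $X$, let $\mathfrak p$ be its image in $\operatorname{Spec}R$, and let $\kappa(v)$ be the residue field of $v$. Abhyankar's inequality [1] states that
$$\rho+\operatorname{trdeg}\bigl(\kappa(v)/\kappa(x)\bigr)\le\dim O_{X,x}.$$
Together with (1.1) and $\dim R/\mathfrak p+\operatorname{ht}\mathfrak p\le\dim R$, it gives
$$\dim R/\mathfrak p+\operatorname{trdeg}\bigl(\kappa(v)/\kappa(\mathfrak p)\bigr)\le n-\rho .$$
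The ring $R/\mathfrak p$ is henselian with residue field $k$. So $\kappa(v)$ is a directed union of fields in $\mathfrak F_{n-\rho}(k)$. Therefore $\varphi_d(\kappa(v))\le\Phi$, where $\Phi$ is the supremum in the statement.

The value group $\Gamma$ is torsion-free of rational rank $\rho$, so $\Gamma/d\Gamma$ has at most $d^\rho$ elements. Consider a diagonal form over $F_v^h$ with more than $d^\rho\Phi$ nonzero coefficients. More than $\Phi$ of them have values in one class modulo $d\Gamma$. After rescaling the variables and dividing by a constant, these coefficients become units. The reduction of the subform they define has a nontrivial zero over $\kappa(v)$. This zero is nonsingular because $d$ is invertible, and so it lifts to $F_v^h$. $\square$

THEOREM 4.2. *Let $k$ be a field of characteristic different from $2$. Suppose that $u(E)\le2^j\nu$ for every finitely generated extension $E$ of $k$ of transcendence degree $j\le n$. Then every $F\in\mathfrak F_n(k)$ satisfies*
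$$u(F)\le2^n\nu+(n+1)n^3\,4^n .$$
*If $k$ has characteristic zero, then*
$$u(F)\le2^n\Bigl(\nu+\sum_{j=1}^n(j+1)j^3\Bigr).$$

*Proof.* Put $B_0=\nu$ and $B_j=2B_{j-1}+2w_j$. We show by induction on $n$ that $u(F)\le B_n$.

If $R$ is a field, and in particular if $n=0$, then $u(F)\le2^n\nu\le B_n$ by hypothesis. Otherwise let $v\in Z$ be nontrivial. Lemma 4.1 and the induction hypothesis give
$$u(F_v^h)\le2^\rho B_{n-\rho}\le2B_{n-1}.$$
A nondegenerate form of dimension greater than $B_n$ thus has Witt index at least $w_n$ over every $F_v^h$. By Theorem 3.4 it is isotropic over $F$.

Finally,
$$B_n=2^n\nu+\sum_{j=1}^n2^{n-j+1}(j+1)j^3r_j .$$
We have $r_j=\binom{2j-2}{j-1}\le4^{j-1}$ in positive characteristic and $r_j=2^{j-1}$ in characteristic zero. Both bounds follow. $\square$

The hypothesis holds with $\nu=2^s$ whenever $k$ is $C_s$. For instance, the fraction fields of $\mathbf F_p[[t_1,\dots,t_n]]$ and $\mathbf Z_p[[t_1,\dots,t_n]]$ have finite $u$-invariant for odd $p$. We now state the result announced in the introduction.

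COROLLARY 4.3. *Let $n\ge2$, and let $F$ be the fraction field of a henselian noetherian local domain of dimension $n$ whose residue field is algebraically closed of characteristic zero. Then $u(F)\le n^52^n$. In particular,*
$$2^n\le u\bigl(\mathbf C((t_1,\dots,t_n))\bigr)\le n^52^n ,$$
*and the same bounds hold for the field of germs of meromorphic functions at a point of $\mathbf C^n$.*

*Proof.* Take $\nu=1$ in Theorem 4.2, and note that $1+\sum_{j\le n}(j+1)j^3\le n^5$ for $n\ge2$. For the lower bound, the form $\langle1,t_1\rangle\otimes\dots\otimes\langle1,t_n\rangle$ is anisotropic even over the larger field $\mathbf C((t_1))\cdots((t_n))$. $\square$

The same induction applies to diagonal forms of any degree.

THEOREM 4.4. *Let $d\ge2$ be invertible in $k$. For $j\le n$, suppose that $\varphi_d(E)\le\nu_j<\infty$ for every finitely generated extension $E$ of $k$ of transcendence degree at most $j$. Define*
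$$\Phi_0=\nu_0,\qquad\Phi_j=\max\bigl\{\nu_j,\ j^2r_j\,(d\,\Phi_{j-1}+1)\bigr\}.$$
*Then $\varphi_d(F)\le\Phi_n$ for every $F\in\mathfrak F_n(k)$.*

*Proof.* We use induction on $n$, and we may assume that $R$ is not a field. Since $\Phi_j\ge d\,\Phi_{j-1}$, Lemma 4.1 gives $\varphi_d(F_v^h)\le d\,\Phi_{n-1}$ for every nontrivial $v\in Z$. A diagonal form with more than $\Phi_n$ nonzero coefficients is a sum of $n^2r_n$ forms in disjoint sets of variables, each having more than $d\,\Phi_{n-1}$ variables. Now apply Corollary 3.3. $\square$

We recall a theorem of Brauer [3], for which [19] gives explicit bounds. If $\varphi_2(F),\dots,\varphi_D(F)$ are finite, then any $\ell$ forms of degree at most $D$ in sufficiently many variables have a common nontrivial zero over $F$. The number of variables needed depends only on $\ell$, $D$ and these invariants. Combined with Theorem 4.4, this gives the following.

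COROLLARY 4.5. *For all $n,s,D,\ell$ there is an integer $N$ with the following property. Let $k$ be a $C_s$ field whose characteristic is zero or greater than $D$, and let $F\in\mathfrak F_n(k)$. Then any $\ell$ forms over $F$ of positive degrees at most $D$, in more than $N$ variables, have a common nontrivial zero.*

This covers systems of arbitrary degree over $\mathbf C((t_1,\dots,t_n))$. It also covers systems of degree less than $p$ over finitely generated extensions of $\mathbf Q_p$.

*Final remarks.* 1. The equality $u(\mathbf C((t_1,\dots,t_n)))=2^n$ remains open for $n\ge3$, and so does the $C_n$ property for $n\ge2$. Our argument needs a large local Witt index, whereas a form of dimension $2^n+1$ is only guaranteed local Witt index one. We have made no attempt to optimize the factor $n^5$.

2. Corollary 3.3 and Theorem 3.4 make no assumption on the residue field $k$. It may be real, or its characteristic may divide $d$. The invertibility of $d$ in $k$ is used only in Lemma 4.1. A uniform bound for $\varphi_d(F_v^h)$ in the wild mixed-characteristic case would therefore remove the restriction on the degree for $p$-adic function fields.
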